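\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\media#1{\langle#1\rangle}
\def\E{\mathbb E}\def\Z{\mathbb Z}\def\ux{{\underline x}}
\def\KK{\mathcal K}\def\HH{\mathcal H}\def\BB{\mathcal B}\def\PP{\mathcal P}
\def\TT{\mathcal T}\def\RR{\mathcal R}\def\LL{\mathcal L}\def\EE{\mathcal E}\def\FF{\mathcal F}
\let\s=\sigma\let\e=\varepsilon\let\la=\lambda\let\om=\omega
\DeclareMathOperator{\Pf}{Pf}

\begin{document}
\title{The massive scaling limit of the spin correlations\\ in non integrable Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional Ising model perturbed by a weak, even, finite range interaction with the symmetries of the square lattice. We prove that its mixed spin and energy correlations agree with those of the nearest neighbor model in the near-critical scaling limit, on both sides of the critical point and for every value of the mass. The perturbation only shifts the critical temperature and rescales the spin, the energy and the mass, and the corrections vanish as a power of the lattice spacing. In particular, the spin-spin correlation converges to the Painlev\'e III scaling function, and the spontaneous magnetization has critical exponent $1/8$. The proof is a fermionic multiscale expansion around a Gaussian integral with branch points at the spins.
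\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and the main results}

Two of the best known exact results on the nearest neighbor (n.n.) Ising model concern its spins near the critical point. The spontaneous magnetization vanishes with exponent $1/8$ \cite{Ya}, and the spin-spin correlation is described by a Painlev\'e III function \cite{WMTB}. Both computations fail once a further interaction is added, however weak. We show that their conclusions remain true.

On a square torus of side $M$, with spins $\s_x=\pm1$, let
\begin{equation}
H_M=-\sum_b\e_b-\la\sum_Yv(Y)\prod_{x\in Y}\s_x ,
\end{equation}
where $\e_b$ is the product of the spins at the ends of the n.n.\ bond $b$. The real function $v$ is invariant under lattice translations, rotations and reflections. It vanishes unless $Y$ has even cardinality and bounded diameter, and it may have either sign. We take $M=L^N$, where $L$ is a large odd absolute constant fixed in the proof, and write $\media\cdot_{\la,\beta}$ for any limit point of the Gibbs measures as $N\to\infty$. The observables are
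\begin{equation}
O=\s_\ux\prod_{j=1}^k\big(\e_{b_j}-\media{\e_{b_j}}\big),\qquad \s_\ux=\s_{x_1}\cdots\s_{x_n},
\end{equation}
with $n$ even and $n+k\ge2$. Each energy is centered in the state in which $O$ is averaged. We call the $x_i$ and the midpoints of the $b_j$ the \emph{marks}, and denote by $d$ their minimal distance and by $D$ their diameter.

We use the following facts about $\la=0$, where $\beta_c(0)=\frac12\log(1+\sqrt2)$. For $\beta>\beta_c(0)$ \cite{Ya,MW},
\begin{equation}\label{yang}
\lim_{|x|\to\infty}\media{\s_0\s_x}_{0,\beta}=(1-\sinh^{-4}2\beta)^{1/4}.
\end{equation}
If $a\to0$ and $(\beta-\beta_c(0))/a\to m^*\in\mathbb R$, then by \cite{WMTB} and \cite[Theorem 1.1]{CIM}
\begin{equation}\label{wmtb}
a^{-1/4}\media{\s_0\s_{\lfloor x/a\rfloor}}_{0,\beta}\to\Xi(|x|,m^*)\in(0,\infty),\qquad x\neq0,
\end{equation}
where $\Xi$ is the Painlev\'e III scaling function. Together with the inequalities of Griffiths, Messager--Miracle-Sol\'e \cite{MMS} and Newman \cite{Ne}, this gives
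\begin{equation}\label{size}
C_{n,K}^{-1}\le d^{n/8}\media{\s_\ux}_{0,\beta}\le C_{n,K}\qquad\text{if } D\le Kd,\quad |\beta-\beta_c(0)|D\le K,
\end{equation}
and $d$ is large. Our main result is the following.

\begin{theorem}\label{thm1}
There are $\la_0>0$ and analytic functions $\beta_c(\la)$, $Z_\s(\la)$, $Z_\e(\la)$, $Z^*(\la)$ on $|\la|\le\la_0$, the last three equal to $1$ at $\la=0$, with the following property. Put
\begin{equation}\label{beta0}
\tau=\beta-\beta_c(\la),\qquad \beta_0=\beta_c(0)+Z^*(\la)\tau .
\end{equation}
Let $a\to0$ with $\tau\ne0$ and $\tau/a\to m^*\in\mathbb R$, and let the marks, multiplied by $a$, tend to distinct points of $\mathbb R^2$. Then, for all $n$ and $k$,
\begin{equation}
a^{-n/8-k}\Big[\media O_{\la,\beta}-Z_\s^nZ_\e^k\media O_{0,\beta_0}\Big]\to0 .
\end{equation}
In particular, $a^{-1/4}\media{\s_0\s_{\lfloor x/a\rfloor}}_{\la,\beta}\to Z_\s^2\,\Xi(|x|,Z^*m^*)$.
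\end{theorem}

The case $n=0$ is the main theorem of Giuliani, Greenblatt and Mastropietro \cite{GGM}. For $k=0$, the n.n.\ scaling functions are described in \cite{Pa}.

Theorem \ref{thm1} follows from an estimate at finite lattice spacing. Let $\xi=1/|\tau|$ and $r=\min\{d,\xi\}$. We call the marks \emph{$K$-admissible} if $\min\{D,\xi\}\le Kr$ and, when $\tau<0$, also $D\le K\xi$.

\begin{theorem}\label{thm2}
Let $\vartheta=1/300$. For all $n,k,K$ there are $C',r_0$ such that, if $|\la|\le\la_0$, $\tau\neq0$, the marks are $K$-admissible and $r\ge r_0$, then
\begin{equation}\label{main}
\big|\media O_{\la,\beta}-Z_\s^nZ_\e^k\media O_{0,\beta_0}\big|\le C'r^{-k-\vartheta}\media{\s_\ux}_{0,\beta_0}.
\end{equation}
\end{theorem}

This bound is uniform as $\tau\to0$, so it passes to any limit of the states as $\beta\to\beta_c(\la)$. For $\tau>0$ it also allows two spins to be arbitrarily far apart, which gives access to the order parameter.

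\begin{theorem}\label{thm3}
For $|\la|\le\la_0$ and small $\tau>0$, the limit $\mathsf M^2=\lim_{|x|\to\infty}\media{\s_0\s_x}_{\la,\beta}$ exists, and
\begin{equation}
\mathsf M=Z_\s\,(8\sqrt2\,Z^*\tau)^{1/8}\big(1+O(\tau^\vartheta)\big).
\end{equation}
The susceptibility $\chi_\la(\beta)=\sum_x(\media{\s_0\s_x}_{\la,\beta}-\mathsf M^2)$ satisfies
\begin{equation}\label{chi}
\chi_\la(\beta)=Z_\s^2\,\chi_0(\beta_0)\big(1+O(\tau^\vartheta)\big)+O(\tau^{-7/4+\vartheta}).
\end{equation}
\end{theorem}

Recall that $\chi_0(\beta_0)$ is of order $\tau^{-7/4}$ \cite{WMTB}, so the last term is subdominant.

\subsection{Spin correlations, fermions and earlier work}

The fermionic Renormalization Group approach to perturbed Ising models is due to Pinson and Spencer, see \cite{Sp}. In \cite{GGM} it gave the massive and massless limits of the energy correlations. It was then extended, at the critical point, to energy correlations in cylinders \cite{AGG} and to boundary spins \cite{CGG}. These observables are local in the fermions. A bulk spin is not, and its treatment was posed as an open problem in \cite{GGM,Gi}.

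The closest result is a recent preprint of OpenAI \cite{OAI}. For the same class of interactions, it proves convergence of the mixed spin and energy correlations exactly at $\beta_c(\la)$, in the plane and in smooth domains. It works in the spin variables, with conditional expectations in the critical n.n.\ measure. Its theorem does not cover $\beta\ne\beta_c(\la)$ and gives no rate of convergence. To our knowledge, the massive limit with $n>0$, the rate in \eqref{main} with $n>0$, and Theorem \ref{thm3} are new. We use no result of \cite{OAI}, although we also tune the temperature first and then follow each insertion separately until it approaches the others. For \emph{integrable} models on isoradial graphs, universality of \eqref{wmtb} was proved in \cite{CIM}.

We keep the spins in the Gaussian part of the fermionic integral, where they are branch points, or \emph{vortices}. Near a vortex the field has one real singular mode, of type $|y|^{-1/2}$. This mode is marginal, but a Grassmann monomial contains it at most once. Hence all even terms attached to a vortex are irrelevant, except for a constant, which becomes $\log Z_\s$.

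Several tools come from elsewhere. Proposition \ref{grass} is a variant of \cite[Proposition 1]{GGM}. The orthogonal matrix $U$ below is the network form of the Ising model \cite{MC}. Identity \eqref{lis} refines a norm bound of Lis \cite{Li}. The singular mode is the vortex zero mode of \cite{RG}, and explicit lattice versions of it are used in \cite{CHI,CIM}. The finite range decomposition follows \cite{Ba}, the polymer scheme follows \cite{Br}, and the cumulant bound in Lemma \ref{cum} is from \cite{FMN}.

Our results fall short of the full universality conjecture. We need small $\la$ and square symmetry, and we work only in the plane. For $\tau<0$ we do not treat distances much larger than $\xi$, so the high temperature susceptibility is not covered. The exponent $\vartheta$ is far from optimal, and for $n=0$ a better one is given in \cite{GGM}.

Section \ref{s2} contains the Grassmann representation and the spectral estimates. Section \ref{s3} describes the multiscale integration, and Section \ref{s4} proves the theorems. Constants $C$, and those implicit in $\lesssim$, are absolute and independent of $L$. Constants $C_L$ may depend on $L$ and $v$, and constants $C'$ also on $n,k,K$.

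\section{The Grassmann representation with vortices}\label{s2}

\subsection{The generating function for the mixed correlations}

We draw the spins on the faces of the torus $\Z_M^2$, whose sites we denote by $y,z$. Each bond $b$ is identified with the edge that it crosses.

For $h\ge0$ put $\ell=\ell_h=L^h$. An \emph{$h$-block} is a square of side $\ell$ centered in $\ell\Z^2$, or the whole torus if $\ell\ge M$. A \emph{polymer} $X$ is a connected union of $|X|$ blocks, and $X^{(i)}$ is $X$ enlarged by $i$ layers of blocks. A \emph{potential} is a family $V(X)$ indexed by polymers. In an exponent it stands for $\sum_XV(X)$. Given submultiplicative norms $|\cdot|_X$ and $|\cdot|'_X$, nonincreasing in $X$ and possibly infinite, we set
\begin{equation}\label{norms}
\|V\|=\sup_B\sum_{X\supset B}e^{|X|}|V(X)|_X,\qquad \|W\|'=\sup_B\sum_{X\supset B}e^{|X|/1000}|W(X)|'_X ,
\end{equation}
where $B$ runs over blocks.

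\begin{lemma}\label{cum}
Let $\E$ be a linear map between commutative algebras with $\E1=1$ and $|\E F|'_X\le|F|_X$. Suppose that $\E\prod_iV(X_i)$ always factorizes over the components of the graph in which $i\sim j$ when $X_i^{(10)}\cap X_j^{(10)}\ne\emptyset$. If $\|V\|$ is less than an absolute constant $\e_0$, then on the torus $\E e^V=e^W$, where $W(X)=\E V(X)+N(V)(X)$ and
\[
N(V)(X)=\sum_{q\ge2}\frac1{q!}\sum_{X_1^{(10)}\cup\dots\cup X_q^{(10)}=X}\E^T\big(V(X_1);\dots;V(X_q)\big).
\]
On the torus and on $\Z^2$ the series converges absolutely, and $\|N(V)\|'\le C\|V\|^2$.
\end{lemma}

\begin{proof}
By factorization and Mayer's formula, the cumulant is a sum over partitions of $\{1,\dots,q\}$ into connected sets. Each term is a product of moments times the Ursell coefficient of the quotient graph, which is bounded by its number of spanning trees. A partition together with such a tree can be encoded by a spanning tree of the original graph and a subset of its edges. So the cumulant is at most $2^{q-1}\prod_i|V(X_i)|_{X_i}$ times the number of spanning trees.

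Since $|X_i^{(10)}|\le441|X_i|$, the weight in $\|\cdot\|'$ leaves a spare factor $e^{-|X_i|/2}$ for each $i$. Fix a tree with degrees $d_i$ and sum over the polymers, starting from the leaves. This gives at most $(C\|V\|)^q\prod_i(d_i-1)!$. There are $(q-2)!/\prod_i(d_i-1)!$ such trees, and at most $4^q$ degree sequences.
\end{proof}

Let $e_j$ be the unit vector at angle $j\pi/2$. Take Grassmann variables $\phi_{y,j}$ with $\phi_{y,j+4}=-\phi_{y,j}$, and put $E_b=\phi_{y,j}\phi_{y+e_j,j+2}$ for $b=\{y,y+e_j\}$. For signs $\om_b=\pm1$ and $t=e^{-2\beta_0}$, let
\begin{equation}
S_\om=\sum_y\sum_{0\le i<j\le3}\phi_{y,i}\phi_{y,j}+t\sum_b\om_bE_b .
\end{equation}
This is the action of \cite{GGM}, with $(\phi_0,\dots,\phi_3)=(\overline H,-\overline V,H,-V)$. For arbitrary edge weights in place of $t\om_b$, the integral $\int e^{S_\om}$ is a sum over even subgraphs of $\pm$ the product of their weights, with sign $+$ for the null-homologous ones \cite{Sa,CCK}.

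A \emph{vortex} is a face around which $\prod\om_b=-1$. Changing the sign of all the variables at some sites is a \emph{gauge transformation}. It changes $\om$ but not the vortices.

Join the $x_i$ in pairs by paths, and let $\om=-1$ exactly on the edges crossed an odd number of times. The vortices are then the $x_i$. We also include in $\om$ one of the four periodic or antiperiodic boundary conditions $\alpha$. Summing over $\alpha$ keeps only the null-homologous subgraphs, which are the domain walls of the spins. So, for every polynomial $F$ in the idempotents $n_b=(1-\e_b)/2$,
\begin{equation}\label{walls}
\sum_\s\s_\ux\,t^{\sum_bn_b}F=\frac12\sum_\alpha\int e^{S_\om}\,\E_{-1}F,\qquad \E_{-1}\prod_{b\in I}n_b:=\prod_{b\in I}t\om_bE_b .
\end{equation}

Let $A_1,\dots,A_k$ be commuting sources with $A_j^2=0$. In all norms each source has a weight $w$. For the moment $\beta_0$ is a free parameter near $\beta_c(0)$, and $\nu=\beta-\beta_0$.

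\begin{proposition}\label{grass}
For small $\la,\nu,\zeta$ there is an even Grassmann potential $V_0$ on $0$-polymers, analytic in $(\la,\nu,\zeta,\beta_0)$, such that
\begin{equation}\label{gen}
\sum_\s\s_\ux\, e^{-\beta H_M+\sum_jA_j\e_{b_j}}=\mathcal N\sum_\alpha\int e^{S_\om+V_0},
\end{equation}
with $\mathcal N$ independent of the insertions. The term $V_0(X)$ is a polynomial in the on-site terms of $S_\om$, the $\om_bE_b$ and the sources located in $X$. At $\la=0$, to first order and up to constants,
\begin{equation}\label{first}
V_0=\zeta S_\om-2t\nu\sum_b\om_bE_b-2t\sum_jA_j\om_{b_j}E_{b_j}.
\end{equation}
If $|\cdot|_X$ is the $\ell^1$ norm of the coefficients, with any fixed weight for each field, then $\|V_0\|=O(|\la|+|\nu|+|\zeta|+w)$ when these parameters are small.
\end{proposition}

\begin{proof}
Write $\prod_{x\in Y}\s_x$ as the average of $\prod_{b\in I}(1-2n_b)$ over all bond sets $I$ with boundary $Y$ in the smallest rectangle containing $Y$. This choice respects the lattice symmetries. Apply Lemma \ref{cum} to $\E_{-1}$ and to
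$\nu\sum\e_b+\beta\la\sum v(Y)\prod_{x\in Y}\s_x+\sum A_j\e_{b_j}$,
giving each $n_b$ a large weight. The initial polymers have bounded size, so any exponential weight is available for the output when the parameters are small. Finally substitute $\phi\to\sqrt{1+\zeta}\,\phi$. The Jacobian is constant, and the action produces the extra term $\zeta S_\om$.
\end{proof}

\subsection{Orthogonal form of the action}

On functions with $f(y,j+4)=-f(y,j)$ define the real orthogonal operators
\[
(Rf)(y,j)=f(y,j+1),\qquad (Jf)(y,j)=\om_{\{y,y+e_j\}}f(y+e_j,j+2),\qquad T=RJ .
\]
Think of $(y,j)$ as the corner at $y$ between $e_j$ and $e_{j+1}$. Then $R$ permutes the corners at a site, and $T$ permutes the corners of a face. We have $R^4=J^2=-1$ and $T^4=-1+2\Pi$, where $\Pi$ projects on the corners of the vortices. Put
\[
t=\tan\tfrac\theta2,\quad c=\cos\theta,\quad s=\sin\theta,\quad m=\tfrac\pi4-\theta,\qquad U=R(sJ-c)=sT-cR .
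\]
The operator $U$ is orthogonal, and $m\sim\sqrt2(\beta_0-\beta_c(0))$ is always assumed small. From now on $\xi$ denotes $1/|m|$, which only changes $K$ and the constants in Theorem \ref{thm2}.

We have $S_\om=\frac12\phi\cdot\mathsf D\phi$, where
\begin{equation}\label{D}
\mathsf D=R+R^2+R^3+tJ=\frac{1+R}{1-R}+\frac{1+R^TU}{1-R^TU}=2(1-R)^{-1}(1-U)(1-R^TU)^{-1}.
\end{equation}
The covariance of $\phi$ is $-\mathsf D^{-1}$. Hence the field $\psi=2(1-R^T)^{-1}\phi$, which we use from now on, has covariance
\begin{equation}\label{cov}
G=\frac{1+R}{1-R}-\frac{1+U}{1-U}.
\end{equation}
The operators $-RT$, $-TR$ and their transposes preserve $j$, and they are the four n.n.\ shifts weighted by $\om$. With $\Delta_\om$ the corresponding Laplacian, this gives
\begin{equation}\label{H}
\HH:=2-U^2-U^{-2}=4\sin^2m-cs\,\Delta_\om-2s^2T^2\Pi .
\end{equation}
We also write $\KK=2-U-U^T=|1-U|^2$, so that $\HH=\KK(4-\KK)$. Finally, $R+R^T$ has eigenvalues $\pm\sqrt2$. We denote by $P$ the projection on the eigenvalue $-\sqrt2$. It has rank two at each site.

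\subsection{Spectral estimates}

Here $\|\cdot\|$ is the $\ell^2$ norm, on the torus or on $\Z^2$. Let $f^e$ and $f^o$ be the restrictions of $f$ to even and odd $j$. For each vortex $x_i$ let $\delta_i$ be the indicator of one of its even corners, and put $\eta_i=(\delta_i+T^2\delta_i)/\sqrt2$.

\begin{lemma}\label{spec}
Let $g=(1-U)f$.

\noindent(a) $\|\Pi f\|^2\lesssim\|f\|\|g\|+|m|\|f\|^2$. If $m>0$, then $m\|f\|\lesssim\|g\|$.

\noindent(b) $\|\nabla_\om f^e\|^2\lesssim\|g\|^2+\sum_i|\media{\eta_i,f}|^2$, and $f=(1+U)f^e+g^o$.

\noindent(c) On $\Z^2$ with one vortex, for $1\le\varrho\le\xi$, there is $v_\varrho$ supported within distance $\varrho$ of the vortex, with $\media{\eta_1,v_\varrho}=1$, $\|v_\varrho\|^2\lesssim\varrho$ and $\|(1-U)v_\varrho\|^2\lesssim1/\varrho$.
\end{lemma}

\begin{proof}
We may take $f$ real.

(a) Taking norms in $(1+cR)f=sTf+g$ gives
\begin{equation}\label{lis}
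2\sqrt2\,c\|P^\perp f\|^2+c(2c-\sqrt2)\|f\|^2=2s\media{Tf,g}+\|g\|^2\le4\|f\|\|g\| .
\end{equation}
Since $2c-\sqrt2\sim\sqrt2\,m$, this proves the second claim and bounds $\|P^\perp f\|$. Next,
\[
s(T+T^T-\sqrt2)=2\sqrt2\,cP^\perp+2-2\cos m-\KK .
\]
The projection $\Pi$ commutes with $T$. On its range $T^4=1$, so $T+T^T$ has eigenvalues $0,\pm2$ there. Thus $\|\Pi f\|\lesssim\|P^\perp f\|+m^2\|f\|+\|g\|$, and the first claim follows.

(b) The operator $U$ exchanges even and odd corners. This gives the identity, and also $\media{f^e,\HH f^e}=\|(1-U^2)f^e\|^2\le4\|g\|^2$. On the two even corners of $x_i$, $T^2$ has eigenvalues $\pm1$, and $\eta_i$ is the eigenvector for $+1$. Now use \eqref{H}.

(c) For bounded $\varrho$ take $v_\varrho=\eta_1$. Otherwise let $U_\varrho$ be the operator with mass $-1/\varrho$, and let $F$ reverse the sign at the corner $\delta=\delta_1$. Then $U'=FU_\varrho$ is obtained from $U_\varrho$ by the substitution $(R,T,c,s)\to(-FT,-FR,s,c)$, which reverses the sign of the mass. Moreover $(FT)^4=-1$, while $(FR)^4=1$ at the site of $\delta$. These are the only properties used in (a), apart from orthogonality. So $1-U'$ is invertible, and $|\media{\delta,f}|^2\lesssim\varrho\|(1-U')f\|^2$ for all $f$.

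By duality, $u=(1-U')^{-1}\delta$ satisfies $\|u\|^2\lesssim\varrho$. The symmetric part of $(1-U')^{-1}$ is $\frac12$, so $\media{\delta,u}=\frac12$. Therefore
\[
(1-U_\varrho)u=(2\media{\delta,u}-1)\,\delta=0 .
\]
Going once around the vortex shows that $|\media{\delta,u}|\lesssim\|\nabla_\om u^e\|$, so (b) gives $|\media{\eta_1,u}|\gtrsim1$. Multiply $u$ by a cutoff of radius $\varrho$ and normalize. Both the commutator with the cutoff and $U-U_\varrho$ have norm $\lesssim1/\varrho$.
\end{proof}

Let $\Pf_\alpha=\int e^{S_\om}$, and let $\Pf^0_\alpha$ be the same integral without vortices. For $m\neq0$,
\begin{equation}\label{pf}
\max_\alpha|\Pf_\alpha^0|\le\sum_\alpha\Pf_\alpha^0,\qquad \lim_{M\to\infty}\Pf_\alpha/\Pf^0_\alpha=\media{\s_\ux}_{0,\beta_0}.
\end{equation}
To see the inequality, let $Z_\alpha$ be the sum over all even subgraphs of $\prod t\om_b$, without vortices. Each $Z_\alpha$ is positive, being the high temperature expansion of a partition function. Also $\sum Z_\alpha=\sum\Pf^0_\alpha$, and the periodic $Z_\alpha$ dominates every $|\Pf^0_{\alpha'}|$. The ratio in \eqref{pf} is the vortex-free Gaussian average of a fixed polynomial. That covariance is massive by \eqref{H}, so the ratio has a limit independent of $\alpha$, which \eqref{walls} identifies.

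\begin{lemma}\label{gap}
For $K$-admissible marks, $r$ large and $M$ large, $|1-U|\ge|m|/C'$.
\end{lemma}

\begin{proof}
For $m>0$ this is Lemma \ref{spec}(a). Let $m<0$, and denote by $\tilde U,\tilde\HH$ the operators with mass $|m|$. By Lemma \ref{spec}(a),
$m^2\|f\|^2+|m|\|\Pi f\|^2\lesssim\|(1-\tilde U)f\|^2$.
Conjugation by $(-1)^j$ gives the same bound with $1+\tilde U$. Splitting $f$ according to the sign of $\tilde U+\tilde U^T$, we get $m^2+|m|\Pi\lesssim\tilde\HH$.

By \eqref{H}, $\HH-\tilde\HH=2(c^2-s^2)T^2\Pi$, and $|c^2-s^2|\lesssim|m|$. Hence $\tilde\HH^{-1/2}\HH\tilde\HH^{-1/2}$ is nonnegative, has norm at most $C$, and has at most $4n$ eigenvalues different from $1$. It remains to bound its determinant from below.

We have $\det\HH=\det(1-U)^4$, which by \eqref{D} is $\Pf_\alpha^8$ times a factor independent of $\om$. Without vortices, $\HH=\tilde\HH$. So by \eqref{pf} the determinant tends to the eighth power of the ratio of the n.n.\ correlations $\media{\s_\ux}$ at masses $m$ and $|m|$. Admissibility gives $D\le K^2d$ and $|m|D\le K$, so this ratio is at least $1/C'$ by \eqref{size}. Thus $4\KK\ge\HH\ge m^2/C'$.
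\end{proof}

\subsection{Symmetries and affine modes}\label{sym}

In this subsection $\om=1$. The rotation $\phi_{y,j}\to\phi_{iy,j+1}$ and the reflection $\phi_{y,j}\to i\phi_{\bar y,-j}$, in complex notation, permute the on-site terms and the $E_b$. So they preserve $V_0$. On $\psi$, the rotation commutes with $R$ and $U$. The reflection is $i$ times a signed permutation that conjugates $R$ and $U$ to their transposes. Hence both preserve the covariances $\frac{1+R}{1-R}$ and $U^l-U^{-l}$.

Let $U_c,\KK_c$ be the operators at $m=0$, and put $Q=U_c-U_c^T$. On constants $T=R^3$. The Fourier symbols therefore satisfy
\begin{equation}\label{symb}
\KK_c(0)=4P^\perp,\qquad Q(0)=0,\qquad \KK(p)-\KK_c(p)=O(|m||p|+m^2).
\end{equation}
Since $\KK_c\ge0$, also $P\KK_c(p)P=O(|p|^2)$. So the space $\PP$ of affine solutions of $\KK_cf=0$ consists of the functions
\[
f(y)=\mathsf a+\sum_{i=1,2}(y-z)_i\mathsf b_i+\mathsf a',
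\]
where $\mathsf a,\mathsf b_i\in\operatorname{Ran}P$ are arbitrary and $\mathsf a'\in\operatorname{Ran}P^\perp$ is a linear function of $\mathsf b$. Let $\PP_0$ be the subspace $\mathsf b=0$ and $\PP_1$ the subspace $\mathsf a=0$. We identify quadratic Grassmann polynomials with antisymmetric bilinear forms on functions $f$.

\begin{lemma}\label{two}
Let a quadratic polynomial be invariant under the rotations and reflections about $z$. On $\PP_0\times\PP$ it agrees with a unique linear combination of $\mu_z=\frac12\psi_z\cdot PR^2\psi_z$ and $\psi_z\cdot(Q\psi)_z$.
\end{lemma}

\begin{proof}
Since $\dim\PP_0=2$, on $\PP_0\times\PP_0$ it is a multiple of $\mu_z$. On $\PP_0\times\PP_1$ it has the form $\sum_i\mathsf a\cdot\Lambda_i\mathsf b_i$. The rotation by $\pi$ acts on $\operatorname{Ran}P$ as a quarter turn, which forces the $2\times2$ matrices $\Lambda_i$ to be symmetric and traceless.

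Write $Q=\sum_i\Gamma_i\partial_i$ to first order. The $\Gamma_i$ are symmetric. They commute with $P$ because $[Q,\KK_c]=0$, and $(p\cdot\Gamma)^2=|p|^2/2$ because $Q^2=-\HH$. So they are a basis of the traceless symmetric matrices on $\operatorname{Ran}P$. The matrix expressing $\Lambda$ in terms of $\Gamma$ commutes with the symmetries of the square, and is therefore scalar.
\end{proof}

We need these two coefficients for the terms in \eqref{first} at $m=0$. The share of $\sum E_b$ at $z$ is $\frac12\phi_z\cdot(J\phi)_z$. Its $\mu_z$ coefficient is nonzero, because $J=R^2$ on constants. The share of $S_\om$ is $\frac12\phi_z\cdot(\mathsf D\phi)_z$. Its $\mu_z$ coefficient vanishes, because $\mathsf D\PP_0=0$. Its other coefficient does not. Indeed, for $\mathsf a,\mathsf b\in\operatorname{Ran}P$ we have $\mathsf a\cdot\mathsf D(y_1\mathsf b)=t\,[\mathsf a(0)\mathsf b(2)+\mathsf a(2)\mathsf b(0)]$ at $y=0$, and the components $j=0,2$ are free coordinates on $\operatorname{Ran}P$.

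\section{Multiscale integration}\label{s3}

\subsection{The single scale propagators and the norms}

Let $\chi$ be smooth and even, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Put
\[
G_0=\frac{1+R}{1-R},\qquad G_h=-\sum_{l\ge1}\big[\chi(l/\ell_h)-\chi(l/\ell_{h-1})\big](U^l-U^{-l})\quad(h\ge1).
\]
If $1-U$ is invertible, then $G=\sum_hG_h$. Each $G_h$ has range less than $\ell=\ell_h$ and depends on $\om$ only within that range. By Poisson summation and the spectral theorem,
\begin{equation}\label{decay}
|G_h|\le C_{L,q}\,\ell\,(1+\ell|1-U|)^{-q}\qquad\text{for every }q .
\end{equation}

Let $h_\xi$ be the last scale with $\ell\le\xi$. Let $h_g>h_\xi$ be the first scale at which Lemma \ref{gap} guarantees $\ell|1-U|\ge1$. Then $h_g-h_\xi\le C'$. We always take $M\gg\ell_{h_g}$. For $h\le h_g$ define seminorms on test functions by
\begin{align*}
\|f\|_{h,X}&=C_*\max_{B\subset X}\sum_{i=0}^4\ell^{\,i-1/2}\|(1-U)^if\|_{\ell^2(B^{(5)})},\\
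\|f\|^\infty_{h,X}&=\ell^{1/2}\max_{X^{(1)}}\big(|f|+\ell|\nabla f|+\ell^2|\nabla^2f|+\ell^2|\KK_cf|\big).
\end{align*}
For $h>h_g$ put $\|f\|_{h,X}=L^{3(h-h_g)}\|f\|_{h_g,X}$.

The \emph{hull} of $X$ is the smallest rectangle containing $X^{(20)}$. We call $X$ \emph{regular} if its hull contains no vortex and does not wrap around the torus. The pointwise seminorm does not depend on $m$. It is used only for regular $X$ and $h\le h_\xi$, in the gauge $\om=1$. In that case, for a large absolute constant $C_*$,
\begin{equation}\label{dom}
\|f\|^\infty_{h,X}\le\|f\|_{h,X}.
\end{equation}
Indeed, by \eqref{H} the sum defining $\|f\|_{h,X}$ controls $\ell^{2i-1/2}\|\Delta^if\|$ for $i\le2$ and $\ell^{2i+3/2}\|\Delta^i\KK f\|$ for $i\le1$ on $B^{(3)}$, when $h\ge1$. Interior estimates for the discrete Laplacian turn these into pointwise bounds, and \eqref{symb} replaces $\KK$ by $\KK_c$. For $h=0$ the claim is trivial.

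Write $\psi(u)=\sum u(y,j)\psi_{y,j}$, and let $|u|_{h,X}$ be the norm dual to either seminorm. It is finite only if $u$ is supported in $X^{(9)}$. For a Grassmann polynomial $F$ put
\[
|F|_{h,X,\rho}=\inf\sum|\mathsf c|\prod_i\rho|u_i|_{h,X},
\]
with the infimum over all representations $F=\sum\mathsf c\,\psi(u_1)\cdots\psi(u_l)$. In \eqref{norms} we take $|\cdot|_X=|\cdot|_{h,X,2\rho}$ and $|\cdot|'_X=|\cdot|_{h,X,\rho}$. By \eqref{dom}, a bound on a potential in the pointwise norms implies the same bound in the $\ell^2$ norms. Let $\E_h$ be Gaussian convolution with covariance $G_h$.

\begin{lemma}\label{gram}
There is $\rho=\rho(L)$ such that $\E_h$ satisfies the hypotheses of Lemma \ref{cum}, for both families of norms. On $\Z^2$ with $\om=1$, in the pointwise norms and for $|m|\ell\le1$, the map $V\mapsto W$ is twice differentiable in $m$, and each derivative costs a factor $C_L\ell$.
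\end{lemma}

\begin{proof}
Factorization follows from the finite range. Suppose that $\Omega$ is a real positive operator such that $\|\Omega f\|$ dominates the seminorms of $f$, up to a constant. Then $\|\Omega^{-1}u\|\lesssim|u|_{h,X}$. By the Gram--Hadamard inequality, the expectation of $\prod_i\psi(u_i)$ is at most $\prod_i\rho|u_i|_{h,X}$ as soon as $\rho^2\ge C\|\Omega G_h\Omega\|$. This gives $|\E_hF|'_X\le|F|_X$. If we double $\rho$, the series for $W$ converges uniformly for all covariances of range less than $\ell$ in a complex ball of the norm $\|\Omega\cdot\Omega\|$. So $W$ is analytic in the covariance.

For the $\ell^2$ norms and $h\le h_g$, take $\Omega_h=\ell^{-1/2}(1+\ell|1-U|)^4$. For $h>h_g$ take $L^{3(h-h_g)}\Omega_{h_g}$. In both cases \eqref{decay} with $q=8$ gives $\|\Omega G_h\Omega\|\le C_L$. In the second we use $\ell_{h_g}|1-U|\ge1$.

For the pointwise norms take
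$\Omega(p)=\ell^{-1/2}(1+\ell|p|)^2[(1+\ell|p|)^2+\ell^2\KK_c(p)]$,
which dominates them by Cauchy--Schwarz. It suffices to show that $\|\Omega\,\partial_m^iG_h\,\Omega\|\le C_L\ell^i$ for $i\le2$. For $h\geq1$ we have $G_h=(U-U^T)\varphi(\KK)$, and Poisson summation gives $|\varphi^{(i)}(E)|\le C_{L,q}\ell^{2+2i}(1+\ell^2E)^{-q}$ on $[0,4]$.

Since $\KK(4-\KK)$ has a scalar symbol, $\KK(p)$ has for small $(p,m)$ a double eigenvalue $E\asymp|p|^2+m^2$, with a smooth projection $\tilde P$. The rest of the spectrum is bounded away from zero and contributes $O(\ell^{-q})$ for every $q$. At $(p,m)=0$ the smooth function $(U-U^T)\tilde P$ vanishes. Both $E$ and $\KK_c\tilde P$ vanish there to second order, by \eqref{symb}. Hence the factors of
\[
(\Omega\tilde P)\cdot(U-U^T)\tilde P\cdot\varphi(E)\cdot(\tilde P\Omega)
\]
have sizes $\ell^{-1/2},\ell^{-1},\ell^2,\ell^{-1/2}$, and each $m$-derivative costs $\ell$. This holds up to powers of $1+\ell|p|$, which the decay of $\varphi$ absorbs.
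\end{proof}

\subsection{The iterative step: localization and reblocking}\label{step}

Let $\overline X$ be the smallest $(h+1)$-polymer containing $X$. We have $|\overline X|\le|X|$ and, as $X$ is connected, $|\overline X|\le C+C|X|/L$. So for large $L$
\begin{equation}\label{geom}
|X|^{10}e^{2|\overline X|}\le Ce^{|X|/2000}.
\end{equation}

Let $\TT_zf\in\PP$ be the affine mode whose $\mathsf a$ and $\mathsf b_i$ are the value and the symmetric differences of $Pf$ at $z$. Write $\TT_z=\TT^0_z+\TT^1_z$ for its parts in $\PP_0$ and $\PP_1$. If $z\in X$ and $\|f\|^\infty_{h+1,\overline X}\le1$, then in the seminorm $\|\cdot\|^\infty_{h,X}$
\begin{equation}\label{taylor}
\|f\|,\ \|\TT^0_zf\|\le L^{-1/2},\qquad \|f-\TT^0_zf\|,\ \|\TT_z^1f\|\lesssim|X|L^{-3/2},\qquad\|f-\TT_zf\|\lesssim|X|^2L^{-5/2}.
\end{equation}
For the $P$ component this is Taylor's formula along a path in $X^{(1)}$. For the other component use $4P^\perp f=\KK_cf+O(\nabla f)$, applied also to $\nabla f$ and to $f-\TT_zf$.

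We now define the iteration. Set aside the field-independent parts $\kappa_{-1}(X)$ of $V_0$. Given $V_h$, let $W_h=\E_hV_h+N(V_h)$, and set aside its field-independent parts $\kappa_h(X)$. Then $V_{h+1}=\BB W_h$ is obtained by moving the rest of each $W_h(X)$ to $\overline X$, with one exception. Suppose that $h<h_\xi$, that $X$ is regular and that $|X|\le L$. Let $W^{(2)}(X)$ be the source-free quadratic part of $W_h(X)$. For each block $B\subset X$ with center $z$, the piece $|X|^{-1}W^{(2)}(X)\circ\TT_z$ is moved to $\overline B$ instead of $\overline X$.

Thus $\E_he^{V_h}=e^{\sum_X\kappa_h(X)+V_{h+1}}$. By induction we have the following \emph{locality property}: $V_h(X)$ and $W_h(X)$ depend only on the sources in $X$ and, gauge covariantly, on $\om$ in the hull of $X$. In particular, on regular polymers their source-free parts are copies of the \emph{bulk flow}, which is the flow on $\Z^2$ with $\om=1$ and no sources.

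In the rest of this subsection and in the next we study the bulk flow, in the pointwise norms. Its potentials are \emph{symmetric}, meaning invariant under $\ell\Z^2$ and under the rotations and reflections about block centers. The symmetric potentials supported on single blocks
\[
F^\nu_h(B)=\rho^{-2}\ell^{-1}\sum_{y\in B}\mu_y,\qquad F^\zeta_h(B)=\rho^{-2}\sum_{y\in B}\psi_y\cdot(Q\psi)_y
\]
have norm at most $C$. They satisfy $\BB\E_hF_h^\nu=LF^\nu_{h+1}$ and $\BB\E_hF^\zeta_h=F^\zeta_{h+1}$.

\begin{lemma}\label{bulk}
For symmetric $W$ and $h<h_\xi$ there is a linear decomposition
\[
\BB W=L\,\LL^\nu(W)F^\nu_{h+1}+\LL^\zeta(W)F^\zeta_{h+1}+\RR W,
\]
with $|\LL^\nu(W)|+|\LL^\zeta(W)|\le C\|W\|'$ and $\|\RR W\|\le CL^{-1}\|W\|'$.
\end{lemma}

\begin{proof}
A new block contains $L^2$ old ones, so we need a gain $CL^{-3}$ in each term of $\RR W$. Powers of $|X|$ are absorbed by \eqref{geom}. By \eqref{taylor}, each field gains $2L^{-1/2}$, where the factor $2$ restores the weight $2\rho$. This suffices in degree at least six. For $|X|>L$ the spare factor $e^{-|X|/2000}$ suffices.

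In degree four, split each field by means of $1=\TT^0_z+(1-\TT^0_z)$. As $\dim\PP_0=2$, at most two factors $\TT_z^0$ survive, and the gain is $CL^{-4}$.

In degree two, $W^{(2)}(X)-W^{(2)}(X)\circ\TT_z$ gains $CL^{-3}$. The pieces collected at $B$ add up to an invariant quadratic polynomial of norm at most $C\|W\|'$. By Lemma \ref{two} it agrees on $\PP_0\times\PP$ with a unique combination $\LL^\nu F_h^\nu(B)+\LL^\zeta F_h^\zeta(B)$. This defines and bounds the coefficients. In the difference, the terms $\TT^0\TT^0$ and $\TT^0\TT^1$ cancel, and all others gain $CL^{-3}$.
\end{proof}

\subsection{The flow of the running coupling constants}

\begin{proposition}\label{flow}
There are analytic functions $\nu_c,\zeta_c,\varkappa$ of $\la$, vanishing at $0$, such that for
$\zeta=\zeta_c$ and $\nu=\nu_c+\varkappa\,(\beta_0-\beta_c(0))$ the bulk flow $V_h(m)$ satisfies
\[
\|V_h(0)\|\le C_L|\la|\ell^{-1/2}\quad(h\ge0),\qquad\|V_h(m)-V_h(0)\|\le C_L|m|\ell^{1/2}\quad(h\le h_\xi).
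\]
\end{proposition}

\begin{proof}
Write $V_h=\nu_hF_h^\nu+\zeta_hF^\zeta_h+I_h$ and $Y_h=\E_hI_h+N(V_h)$. The flow is generated by
\begin{equation}\label{beta}
\nu_{h+1}=L(\nu_h+\LL^\nu Y_h),\qquad\zeta_{h+1}=\zeta_h+\LL^\zeta Y_h,\qquad I_{h+1}=\RR Y_h .
\end{equation}

\emph{The critical trajectory.} Let $m=0$. For small $I_0$, replace the first two equations by
\[
\nu_h=-\sum_{j\ge h}L^{h-j}\LL^\nu Y_j,\qquad\zeta_h=-\sum_{j\ge h}\LL^\zeta Y_j .
\]
By Lemmas \ref{cum} and \ref{bulk}, this system is a contraction on a small ball of sequences, for the norm $\sup_h\ell_h^{1/2}\max\{\|I_h\|,(|\nu_h|+|\zeta_h|)/C\}$ with $C$ large. Its solution defines an analytic map $\Theta(I_0)=(\nu_0,\zeta_0)$. For quadratic $I$,
\[
D\Theta(0)I=-(\LL^\nu I,\LL^\zeta I)+O(\|I\|/L),
\]
with an absolute constant. By \eqref{first} and the end of Section \ref{sym}, the Jacobian of $\rho^{-2}\Theta(V_0)$ in $(\nu,\zeta)$ at the origin is a fixed invertible triangular matrix plus $O(1/L)$. The implicit function theorem gives $\nu_c,\zeta_c$ with $\Theta(V_0)=0$. They are real for real $\la$. This proves the first bound.

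\emph{The choice of $\varkappa$.} Start \eqref{beta} from $(0,0,V_0)$. Differentiate it along the critical trajectory, either in $\nu$ or in $\beta_0$ at fixed $\nu$. The linearized map is the triangular linear part of \eqref{beta}, with diagonal entries $L$, $1$ and $O(1/L)$, plus a perturbation of norm $C_L|\la|\ell^{-1/2}$. By Lemma \ref{gram} there is also a forcing term of size at most $C_L|\la|\ell^{1/2}$.

The perturbations are summable, so the derivatives are at most $C_L\ell$. Inserting this bound in the equations gives
\[
\|\dot I_h\|+|\dot\zeta_h|+|\dot\nu_h-\mathsf s\,\ell|\le C_L\ell^{1/2},
\]
with $\mathsf s$ analytic in $\la$. Call $\mathsf s_\nu$ and $\mathsf s_\beta$ its values for the two derivatives. At $\la=0$ we have $\mathsf s_\nu\ne0$ by the computation of the Jacobian, and $\mathsf s_\beta=0$. Put $\varkappa=-\mathsf s_\beta/\mathsf s_\nu$. Along the line in the statement, the $m$-derivative then satisfies $\|\dot V_h\|\le C_L\ell^{1/2}$.

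\emph{The remainder.} Let $\delta_h=\|V_h(m)-V_h(0)-m\dot V_h\|$, so that $\delta_0\le C_Lm^2$. One step of the flow has Lipschitz constant $CL$. Expand the step applied to $V_h(0)+m\dot V_h$ to second order in $m$. By Lemma \ref{gram},
\[
\delta_{h+1}\le CL\,\delta_h+C_Lm^2\big(\|\dot V_h\|^2+\ell\|\dot V_h\|+\ell^2\|V_h(0)\|\big)\le CL\,\delta_h+C_Lm^2\ell^{3/2}.
\]
Since $CL<\frac12L^{3/2}$, we get $\delta_h\le C_Lm^2\ell^{3/2}\le C_L|m|\ell^{1/2}$ for $h\le h_\xi$. This is at most $C_L|m|^{1/2}$, so the flow stays in the domain of Lemma \ref{cum}.
\end{proof}

We make this choice of $\nu,\zeta$ from now on. Since $\beta=\beta_0+\nu$, it is exactly \eqref{beta0}, with $\beta_c(\la)=\beta_c(0)+\nu_c$ and $Z^*=1/(1+\varkappa)$. For $h\le h_\xi$, the norm of the bulk flow is at most
\begin{equation}\label{bh}
b_h:=C_L(|\la|+|m|^{1/4})\,\ell^{-1/4}.
\end{equation}

\subsection{Contraction near the vortices}

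We return to the $\ell^2$ norms. For $h<h_g$ we trivially have $\|f\|_{h,B}\le L^{1/2}\|f\|_{h+1,\overline B}$. The next lemma improves on this.

\begin{lemma}\label{reg}
Let $h<h_g$ and $\|f\|_{h+1,\overline B}\le1$.

\noindent(a) If $\media{\eta_i,f}=0$ for all vortices in $\overline B^{(5)}$, then $\|f\|_{h,B}\le CL^{-1/4}$.

\noindent(b) If $h<h_\xi$ and $\overline B^{(5)}$ contains at most one vortex, then $\|f\|_{h,B}\le CL^{1/8}$.

\noindent(c) If $h<h_\xi$ and $\ell\ge C'_1r$, with $C_1'$ large, then $\|f\|_{h,B}\le CL^{-1/4}$.
\end{lemma}

\begin{proof}
The terms with $i\ge1$ in the seminorm gain $L^{1/2-i}$, so we only have to bound $\|f\|_{\ell^2(B^{(5)})}$. Put $\ell'=L\ell$. Multiply $f$ by a cutoff with gradient $\lesssim1/\ell'$, equal to $1$ on $\overline B^{(1)}$, supported in $\overline B^{(4)}$ and constant on the corners of each face. We may then regard $f$ as a function on $\Z^2$, with
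\[
\|f\|\lesssim\ell'^{1/2},\qquad\|(1-U)f\|\lesssim\ell'^{-1/2}.
\]

We use the Gagliardo--Nirenberg inequality $\|F\|_8\lesssim\|F\|^{1/4}\|\nabla F\|^{3/4}$ on $\Z^2$. Combine it with H\"older's inequality, the bound $|\nabla|F||\le|\nabla_\om F|$ and Lemma \ref{spec}(b). For a square $\Lambda$ of side $l$ and any $u$ orthogonal to all the $\eta_i$, we obtain
\begin{equation}\label{gn}
\|u\|_{\ell^2(\Lambda)}\lesssim l^{3/4}\|u\|^{1/4}\|(1-U)u\|^{3/4}.
\end{equation}
With $u=f$ and $\Lambda=B^{(5)}$ the right side is $\lesssim\ell^{1/2}L^{-1/4}$, which proves (a).

If $h<h_\xi$, Lemma \ref{spec}(a) gives $\sum_i|\media{\eta_i,f}|^2\lesssim1$. Let $\varrho\le\ell'$ be at most a quarter of the distance between vortices. At each vortex subtract from $f$ the multiple $\media{\eta_i,f}v_\varrho$ of the function in Lemma \ref{spec}(c), and apply \eqref{gn} to the rest. For $l\ge\varrho$ this gives
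\begin{equation}\label{noconc}
\|f\|_{\ell^2(\Lambda)}\lesssim l^{3/4}\ell'^{1/8}\varrho^{-3/8}.
\end{equation}
For (b), work in the plane with the single vortex of $\overline B^{(5)}$, and take $\varrho=\ell$.

In case (c) we have $\xi>Kr$, so $D\le Kr$ by admissibility. Work in the plane with all $n$ vortices. As $n$ is even, we can choose $\om=1$ outside a square of side $CKr$. Let $\Lambda$ be a concentric square three times as large. By \eqref{noconc} with $\varrho=r/4$,
\[
\|f\|_{\ell^2(\Lambda)}\le C'\ell'^{1/2}(r/\ell')^{3/8}.
\]
Let $u$ be $f$ times a cutoff that vanishes near the smaller square and equals $1$ near the complement of $\Lambda$. On $u$, the operator $U$ acts as the translation invariant one. We have $(1-U)u=g_1+g_2$, where $\|g_1\|\lesssim\ell'^{-1/2}$, and $g_2$ is supported in $\Lambda$ with $\|g_2\|\lesssim\|f\|_{\ell^2(\Lambda)}/r$.

Let $u_2$ have Fourier transform $1_{|p|>1/\ell'}(1-U(p))^{-1}\hat g_2(p)$. By \eqref{H}, $|1-U(p)|\gtrsim|p|$. Splitting the integral at $|p|=1/r$ gives
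\[
\|u_2\|^2\lesssim\|g_2\|_1^2\log(\ell'/r)+r^2\|g_2\|^2\le C'\ell'(r/\ell')^{3/4}\log(\ell'/r).
\]
For large $C_1'$, both $\|u_2\|$ and $\|f\|_{\ell^2(\Lambda)}$ are at most $\ell^{1/2}L^{-1/4}$. Finally $\|u-u_2\|\lesssim\ell'^{1/2}$ and $\|\nabla(u-u_2)\|\lesssim\ell'^{-1/2}$, so $u-u_2$ is bounded as in (a).
\end{proof}

Call a term of a potential \emph{marked} if it contains a source or its polymer is not regular.

\begin{proposition}\label{contr}
Suppose that $W$ has only marked terms, or that $h\ge h_\xi$. Then $\|\BB W\|\le\gamma_h\|W\|'$, where
\[
\gamma_h=\begin{cases}CL^{-1/8}&\text{if $h<h_\xi$, and $\ell\le d/L^3$ or $\ell\ge C_1'r$,}\\ CL^{-4}&\text{if }h\ge h_g,\\ C'&\text{on the remaining scales, of which there are at most $C'$.}\end{cases}
\]
The same bounds hold with the weight $e^{2|X|}$ in the norm of $\BB W$.
\end{proposition}

\begin{proof}
For $h\ge h_g$ each field gains $2L^{-3}$, and the sum over blocks costs $L^2$.

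Let $h<h_g$, and let $n_X$ be the number of vortices in $\overline X^{(5)}$. Take $u$ with $|u|_{h,X}\le1$. Restrict it to the common kernel of the corresponding $\eta_i$, and extend it by Hahn--Banach. By Lemma \ref{reg}(a), this gives
\[
u=u'+u'',\qquad|u'|_{h+1,\overline X}\le CL^{-1/4},\qquad u''\in\operatorname{span}\{\eta_i\}.
\]
Moreover $|u''|_{h+1,\overline X}\le CL^{1/2}$. If $n_X=1$ and $h<h_\xi$, this improves to $CL^{1/8}$ by Lemma \ref{reg}(b).

A product of more than $n_X$ fields $\psi(u'')$ vanishes. So the norm of a monomial is multiplied by at most $(CL)^{n_X}$, uniformly in its degree. This proves the third case. All monomials have degree at least two. If $n_X\le1$ and $h<h_\xi$, the factor is therefore at most $CL^{1/8-1/4}=CL^{-1/8}$. If $\ell\ge C_1'r$ and $h<h_\xi$, Lemma \ref{reg}(c) gives the same bound for every $n_X$.

It remains to sum over polymers in the first case. If $\ell\le d/L^3$ and $n_X\ge2$, then $|X|\ge n_XL^2$. For these, and for all polymers with $|X|>L$, the spare factor $e^{-|X|/2000}$ beats $L^3(CL)^{n_X}$. Now consider the marked polymers with $|X|\le L$ that meet a given new block. They all lie within distance $C|X|\ell$ of one and the same mark, since the marks are either $L^3\ell$ apart or all within distance $\ell$. The power of $|X|$ in \eqref{geom} then sums over their position, and no factor $L^2$ arises.
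\end{proof}

We now fix $L$ so large that the previous requirements hold, and that $2\gamma_h\le L^{-1/10}$ in the first case and $2\gamma_h\le L^{-3}$ in the second.

For $h<h_\xi$, let $V_h^*$ be the marked part of $V_h$. The rest has norm at most $b_h$, by locality and \eqref{dom}. For $h\ge h_\xi$ put $V^*_h=V_h$ and redefine $b_h=0$. Let $V_h'$ be a second solution of the iteration in which every term contains a source. The solution $V'=0$ is allowed. As long as all norms are below a small absolute constant,
\begin{equation}\label{rec}
\|V^*_{h+1}-V'_{h+1}\|\le2\gamma_h\|V_h^*-V'_h\|+C'b_h .
\end{equation}
Indeed, $\E_h$ is a contraction that keeps each term on its polymer, and $N$ has a small Lipschitz constant. The last term accounts for the bulk part, both inside $N$ and when it is moved to irregular polymers. The latter is bounded by the factor $(CL)^{n_X}$ above. For $\ell\le d/L^3$ the constant $C'$ can be replaced by $C_L$. This is why $\la_0$ does not depend on $n,k,K$.

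\section{The renormalized correlation functions}\label{s4}

In this section the constants in $O(\cdot)$ are of type $C'$. At first the sources have a small fixed weight $w=w_0$. By \eqref{bh} and \eqref{rec}, all norms remain small and
\begin{equation}\label{short}
\|V_h\|=O(\ell^{-1/10})\qquad\text{for }\ell\le\min\{\xi,d/L^3\}.
\end{equation}
We shall use repeatedly that the sum of $|\kappa_h(X)|$ over the non-wrapping polymers whose hull contains a given point is $O(\|V_h\|)$. If the sum is restricted to $|X|\ge l$, it gains a factor $e^{-l/C}$.

\subsection{The renormalization of the spin and of the energy}

Consider the flow on $\Z^2$ with a single mark, so that $d=\infty$. Here $m=0$ is allowed.

\emph{One vortex.} Let $\kappa_h^0$ be the constants of the bulk flow, and put
\[
\Sigma_h(m)=\sum_{j<h}\sum_X\big[\kappa_j(X)-\kappa_j^0(X)\big].
\]
Only irregular polymers contribute, so $\Sigma_{h+1}-\Sigma_h=O(\ell^{-1/10})$.

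\emph{One source.} Let $y$ be an endpoint of its edge, and use the pointwise norms. Write the coefficient of $A$ in $V_h(X)$ as $z_h(X)\mu_y+V_h^\perp(X)$, where the quadratic part of $V^\perp_h(X)$ vanishes on $\PP_0\times\PP_0$. This splitting is bounded by an absolute constant. The term $\mu_y$ has norm of order $\rho^2/\ell$, and $\BB\E_h$ leaves it unchanged. By \eqref{taylor}, terms of type $V^\perp$ gain $CL^{-2}$ under $\BB$. There is no volume factor, since all the polymers contain $y$.

Put $z_h=\sum_Xz_h(X)$, $\bar z_h=\sum_Xe^{|X|}|z_h(X)|$ and $\iota_h=\ell\|V_h^\perp\|$. Then
\[
\max\{\bar z_{h+1}-\bar z_h,\ |z_{h+1}-z_h|\}\le C_L(\iota_h+b_h\bar z_h),\qquad \iota_{h+1}\le CL^{-1}\iota_h+C_Lb_h(\bar z_h+\iota_h).
\]
Hence $\bar z_h$ is bounded, and $\iota_h+|z_{h+1}-z_h|=O(\ell^{-1/4})$.

Neither $\Sigma_h$ nor $z_h$ depends on the position of the mark relative to the blocks, or on the orientation of the bond. Indeed, both are limits as $M\to\infty$ of quantities read off from $\log\E_{h-1}\cdots\E_0e^{V_0}$ on the torus, which does not refer to blocks. For $\Sigma_h$ one uses two distant vortices whose positions are congruent modulo $\ell_h$.

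At $m=0$ the limits $\Sigma(\la)$ and $z(\la)$ as $h\to\infty$ exist. They are analytic, because all the bounds hold for complex $\la$. We have $\Sigma(0)=0$, and $z(0)\ne0$ by \eqref{first} and Section \ref{sym}. Define
\[
Z_\s=e^{\Sigma(\la)},\qquad Z_\e=z(\la)/z(0).
\]
We claim that for $h\le h_\xi$
\begin{equation}\label{holder}
|\Sigma_h(m)-\Sigma(\la)|+|z_h(m)-z(\la)|=O(\ell^{-1/10}+|m|^{1/200}).
\end{equation}
For $\ell\le|m|^{-1/20}$, run the flows with masses $m$ and $0$ in the $\ell^2$ norms of mass $0$. The definition of $G_h$ gives $\|G_h(m)-G_h(0)\|\lesssim\ell^2|m|$, and $\|\Omega_h\|^2\lesssim\ell^7$. By analyticity in the covariance and Proposition \ref{flow}, the difference of the two flows obeys \eqref{rec} with forcing $O(\ell^9|m|)$. So $\Sigma_h$ and $z_h$ change by $O(\ell^{10}|m|)=O(|m|^{1/2})$. The increments on all later scales add up to $O(|m|^{1/200})$. This proves \eqref{holder}.

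\subsection{The mixed correlations}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\delta=1/(600(k+1))$, and let $\ell_*=\ell_{h_*}$ be the last scale below $r^{1-\delta}$. For $h\le h_*$, a polymer whose hull contains two marks has $|X|\ge r^\delta/2$. Polymers of that size contribute $O(e^{-r^\delta/C})$, both to the constants and, by the last assertion of Proposition \ref{contr}, to $\|V_{h_*}^*\|$. By locality, all other marked terms are those of the one-mark flows.

\emph{The potential at scale $h_*$.} Move the terms $A_jz_{h_*}(X)\mu_{y_j}$ with $|X|<r^\delta/2$ to the block of $y_j$. Change the weight of the sources to $w=\e_1\ell_*$, where $\e_1$ is small, depending on $n,k,K$. This multiplies the exponentially small terms by at most a power of $r$. By \eqref{short}, \eqref{holder} and the bound on $\iota_h$,
\begin{equation}\label{start}
\|V^*_{h_*}-V'_{h_*}\|=O(r^{-1/200}),\qquad V'_{h_*}:=z(\la)\sum_jA_j\mu_{y_j},\qquad\|V'_{h_*}\|=O(\e_1).
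\end{equation}

\emph{The larger scales.} Let $V_h'$ be the flow started from $V_{h_*}'$. On all but a bounded number of scales, $2\gamma_h\le L^{-1/10}$. So, for $\e_1$ small and $r$ large, \eqref{rec} gives for all $h\ge h_*$
\begin{equation}\label{long}
\|V_h'\|=O\big(\e_1L^{-(h-h_*)/10}\big),\qquad\|V_h^*-V_h'\|=O\big(r^{-1/200}L^{-(h-h_*)/10}\big).
\end{equation}
The same bounds hold if we remove the vortices, the sources, or both. For $h>h_g$, the remaining covariance $\sum_{j\ge h}G_j$ obeys the Gram bound of scale $h$, and $\|V_h\|\to0$. Therefore
\[
\int e^{S_\om+V_0}=\Pf_\alpha\,\exp\sum_{h\ge-1}\sum_X\kappa_h(X).
\]

\emph{The thermodynamic limit.} Polymers with wrapping hull contribute to the exponent at most $\sum_hC(1+M/\ell)^2e^{-M/(C\ell)}\|V_h\|$. This tends to $0$, because $\|V_h\|$ has a summable bound independent of $M$. All other terms are independent of $\alpha$ and $M$. The unmarked ones cancel when \eqref{gen} is divided by the partition function. By \eqref{pf}, the normalized weights of the four boundary conditions stay bounded, and we obtain
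\begin{equation}\label{final}
\media{\s_\ux e^{\sum A_j\e_{b_j}}}_{\la,\beta}=\media{\s_\ux}_{0,\beta_0}\,e^{\EE(A)},\qquad\EE(A)=\sum_{h\ge-1}\sum_X\big[\kappa_h(X)-\kappa^0_h(X)\big].
\end{equation}

\emph{The comparison.} By \eqref{holder}, the scales $h<h_*$ contribute $n\Sigma(\la)+\sum_j\mathsf c_jA_j+O(r^{-1/200})$ to $\EE$. The coefficients $\mathsf c_j$ come from the one-source flows, so they are the same with and without vortices. By \eqref{long}, the scales $h\ge h_*$ contribute the constants of the flow $V'$, up to $O(r^{-1/200})$. These have norm $O(1)$ and, at fixed $\beta_0$, they depend on $\la$ only through the products $z(\la)A_j$.

The mean $\media{\e_{b_j}}_{\la,\beta}$ is the coefficient of $A_j$ in $\EE$ when the vortices are removed. So centering the energies cancels the $\mathsf c_j$, and
\[
\Big\langle\s_\ux\exp\sum_jA_j\big(\e_{b_j}-\media{\e_{b_j}}\big)\Big\rangle_{\la,\beta}=Z_\s^n\media{\s_\ux}_{0,\beta_0}\exp\big\{\FF(z(\la)A)+O(r^{-1/200})\big\}.
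\]
Here the polynomial $\FF$ has norm $O(1)$ and does not depend on $\la$. The same formula holds for $\la=0$ and $\beta=\beta_0$. In that formula replace $A$ by $Z_\e A$, multiply by $Z_\s^n$, and compare the coefficients of $A_1\cdots A_k$. They differ by $O(w^{-k}r^{-1/200})\media{\s_\ux}_{0,\beta_0}$. Since $w^{-k}=O(r^{-k+k\delta})$ and $k\delta<1/600$, this is \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For small $a$ the marks are $K$-admissible with a fixed $K$, and $r\asymp d\asymp1/a$. By \eqref{size}, $a^{-n/8}\media{\s_\ux}_{0,\beta_0}$ is bounded. Hence the rescaled difference is $O(a^\vartheta)$. The last assertion follows from \eqref{wmtb}.
\end{proof}

\subsection{The spontaneous magnetization}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $m>0$, $n=2$ and $k=0$. Every pair of spins is admissible. By \eqref{final}, $\media{\s_0\s_x}_{\la,\beta}=e^{\EE_x}\media{\s_0\s_x}_{0,\beta_0}$ for $|x|\ge r_0$, with $\EE_x=2\Sigma(\la)+O(r^{-\vartheta})$.

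For $|x|\ge\xi$, \eqref{rec} gives
\[
\|V_h\|=O(\ell^{-1/10})\quad(\ell\le\xi),\qquad\|V_h\|=O\big(\xi^{-1/10}(\xi/\ell)^3\big)\quad(\ell>\xi).
\]
These bounds also hold for the one-vortex flow, whose gap is provided by Lemma \ref{spec}(a). So $\Sigma_\infty(m)$ exists, and it equals $\Sigma(\la)+O(\xi^{-\vartheta})$ by \eqref{holder}. By locality, $\EE_x$ and $2\Sigma_\infty(m)$ differ only through polymers whose hull contains both points. Hence
\[
|\EE_x-2\Sigma_\infty(m)|\le C'\sum_h\|V_h\|e^{-|x|/(C\ell)}=O\big(\xi^{-1/10}(\xi/|x|)^3\big).
\]
With \eqref{yang}, this shows that $\mathsf M=e^{\Sigma_\infty(m)}(1-\sinh^{-4}2\beta_0)^{1/8}$. The first claim follows, since $1-\sinh^{-4}2\beta_0=8\sqrt2\,Z^*\tau+O(\tau^2)$.

For the susceptibility we have
\[
\chi_\la(\beta)-e^{2\Sigma_\infty(m)}\chi_0(\beta_0)=O(1)+\sum_{|x|\ge r_0}\media{\s_0\s_x}_{0,\beta_0}\big(e^{\EE_x}-e^{2\Sigma_\infty(m)}\big).
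\]
By \eqref{size} and \cite{MMS}, $\media{\s_0\s_x}_{0,\beta_0}=O(\min\{|x|,\xi\}^{-1/4})$. The summand is therefore $O(|x|^{-1/4-\vartheta})$ for $|x|\le\xi$, and $O(\xi^{-1/4-\vartheta}(\xi/|x|)^3)$ for $|x|>\xi$. The sum is $O(\xi^{7/4-\vartheta})$, which proves \eqref{chi}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGG} G. Antinucci, A. Giuliani, R. L. Greenblatt, \emph{Energy correlations of non-integrable Ising models: the scaling limit in the cylinder}, Commun. Math. Phys. 397 (2023); arXiv:2006.04458.
\bibitem{Ba} R. Bauerschmidt, \emph{A simple method for finite range decomposition of quadratic forms and Gaussian fields}, Probab. Theory Relat. Fields 157 (2013).
\bibitem{Br} D. C. Brydges, \emph{Lectures on the renormalisation group}, IAS/Park City Math. Ser. 16, AMS, 2009.
\bibitem{CGG} G. Cava, A. Giuliani, R. L. Greenblatt, \emph{The scaling limit of boundary spin correlations in non-integrable Ising models}, arXiv:2408.12923.
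\bibitem{CCK} D. Chelkak, D. Cimasoni, A. Kassel, \emph{Revisiting the combinatorics of the 2D Ising model}, Ann. Inst. H. Poincar\'e D 4 (2017).
\bibitem{CHI} D. Chelkak, C. Hongler, K. Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. 181 (2015).
\bibitem{CIM} D. Chelkak, K. Izyurov, R. Mahfouf, \emph{Universality of spin correlations in the Ising model on isoradial graphs}, Ann. Probab. 51 (2023); arXiv:2104.12858.
\bibitem{FMN} V. F\'eray, P.-L. M\'eliot, A. Nikeghbali, \emph{Mod-$\phi$ Convergence}, Springer, 2016, Chapter 9.
\bibitem{Gi} A. Giuliani, \emph{Scaling limits and universality of Ising and dimer models}, arXiv:2110.09372.
\bibitem{GGM} A. Giuliani, R. L. Greenblatt, V. Mastropietro, \emph{The scaling limit of the energy correlations in non integrable Ising models}, J. Math. Phys. 53 (2012); arXiv:1204.4040.
\bibitem{Li} M. Lis, \emph{Phase transition free regions in the Ising model via the Kac--Ward operator}, Commun. Math. Phys. 331 (2014); arXiv:1306.2253.
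\bibitem{MW} B. M. McCoy, T. T. Wu, \emph{The Two-Dimensional Ising Model}, Harvard Univ. Press, 1973.
\bibitem{MC} F. Merz, J. T. Chalker, \emph{Two-dimensional random-bond Ising model, free fermions, and the network model}, Phys. Rev. B 65 (2002).
\bibitem{MMS} A. Messager, S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. 17 (1977).
\bibitem{Ne} C. M. Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete 33 (1975).
\bibitem{OAI} OpenAI, \emph{Conformal universality of bulk Ising correlations under weak interactions}, preprint, September 2026, github.com/openai/math.
\bibitem{Pa} J. Palmer, \emph{Planar Ising Correlations}, Birkh\"auser, 2007.
\bibitem{RG} N. Read, D. Green, \emph{Paired states of fermions in two dimensions with breaking of parity and time-reversal symmetries and the fractional quantum Hall effect}, Phys. Rev. B 61 (2000).
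\bibitem{Sa} S. Samuel, \emph{The use of anticommuting variable integrals in statistical mechanics. I}, J. Math. Phys. 21 (1980).
\bibitem{Sp} T. Spencer, \emph{A mathematical approach to universality in two dimensions}, Physica A 279 (2000).
\bibitem{WMTB} T. T. Wu, B. M. McCoy, C. A. Tracy, E. Barouch, \emph{Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region}, Phys. Rev. B 13 (1976).
\bibitem{Ya} C. N. Yang, \emph{The spontaneous magnetization of a two-dimensional Ising model}, Phys. Rev. 85 (1952).
\end{thebibliography}
\end{document}
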